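\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\tY}{\widetilde{\mathcal{Y}}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Om}{\overline{\mathbb{O}}}
\newcommand{\git}{/\!\!/}
\newcommand{\ham}{/\!\!/\!\!/}
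\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Every conical symplectic resolution is a generalised hyperpolygon space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To any conical symplectic resolution $X\to Y$ we attach a reductive group $G$, whose Weyl group is the Namikawa Weyl group, and a canonical affine symplectic $G$-variety $M$. We prove that $M\git G\to\g^*\git G$ is the universal Poisson deformation of $Y$, and that all projective crepant resolutions of $Y$ are Hamiltonian reductions of $M\times T^*(G/B)$, related by variation of GIT quotient. This extends the theorem of Brieskorn and Slodowy from Kleinian singularities to all dimensions. We then compute $M$ for $\C^4/G_4$, the one known resolvable symplectic quotient singularity with no known quiver description. Here $G=\SL_3$, and $M$ is the product of the minimal nilpotent orbit closures of $\g_2$ and $\mathfrak{so}_7$.
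\end{abstract}

\maketitle

\section{Introduction}

We pursue two goals: (a) to show that the construction of hyperpolygon spaces, suitably generalised, produces \emph{every} conical symplectic resolution; and (b) to make this explicit for the exceptional quotient singularity $\C^4/G_4$.

Our starting point is the theorem of Bellamy--Craw--Rayan--Schedler--Weiss \cite{BCRSW} that the $81$ projective crepant resolutions of the quotient of $\C^4$ by a group of order $32$ are hyperpolygon spaces. Recall that a hyperpolygon space is a Hamiltonian reduction of $(T^*\PP^1)^n$ by $\PGL_2$. Equivalently, it is
\begin{equation}\label{eq:hyp}
\big(M\times T^*(G/B)\big)\ham_\theta\, G:=\big(M\times_{\g^*}T^*(G/B)\big)\git_\theta\, G,
\end{equation}
where $G=\SL_2^n/\{\pm1\}$, $M=T^*(G/\PGL_2)$, and $\theta$ is an ample line bundle on the flag variety $G/B$. We call \eqref{eq:hyp} a \emph{generalised hyperpolygon space} whenever $G$ is connected and reductive, and $M$ is an affine symplectic variety in the sense of \cite{Bea} with a Hamiltonian $G$-action. The fibre product is formed using the moment map $\mu\colon M\to\g^*$ and the Springer map.

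Under the isomorphism of \cite{BCRSW}, the Namikawa Weyl group becomes the Weyl group of $G$ and the movable cone becomes the dominant cone. Goal (a) shows that this part of the coincidence is a general law.

\subsection{The reductive group of a symplectic resolution}
Let $Y$ be a conical symplectic singularity with a projective crepant resolution $\pi\colon X\to Y$. Let $E_1,\dots,E_r$ be the exceptional prime divisors, and let $\ell_i$ be a connected component of a general fibre of $E_i\to\pi(E_i)$. Define $G$ to be the connected reductive group with
\[
\text{character lattice }\Lambda=\Pic(X),\qquad\text{simple roots }\alpha_i=-E_i,\qquad\text{simple coroots }\alpha_i^\vee=\ell_i .
\]
Its Weyl group $W$ is the Namikawa Weyl group. Put $\fP=\Lambda\otimes\C$ and $\fc=\fP/W=\g^*\git G$. Thus $\lambda\in\Lambda$ gives a line bundle on $X$ and one on $G/B$. We write $L_\lambda$ for both, with the convention that strictly dominant weights are ample on $G/B$.

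A general strictly dominant $\theta\in\Lambda$ is ample on a unique projective crepant resolution $X_\theta$ of $Y$, and all such resolutions occur. Let $\cX_\theta\to\fP$ and $\cY\to\fc$ be the universal Poisson deformations of $X_\theta$ and $Y$. Let $\tg\to\g^*\times_\fc\fP$ be the Grothendieck--Springer resolution, and let $\cN\subset\g^*$ be the nilpotent cone. We call an open subset \emph{big} if its complement has codimension at least two.

\begin{thm}\label{thm:main}
There is an affine symplectic variety $M$ with a Hamiltonian $G$-action such that:
\begin{enumerate}
\item[(i)] $M\git G\to\g^*\git G$ is the universal Poisson deformation $\cY\to\fc$;
\item[(ii)] for general strictly dominant $\theta$, there is an isomorphism $(M\times_{\g^*}\tg)\git_\theta\,G\cong\cX_\theta$ over $\cY\times_\fc\fP$, the action of $G$ on the semistable locus is free, and each $L_\lambda$ descends to $L_\lambda$; and
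\item[(iii)] a big open subset of $M$ is a principal $G$-bundle over an open subset of $\cY$.
\end{enumerate}
These properties determine $M$ as a $G$-variety over $\cY\times\g^*$. In particular,
\[
Y\cong\mu^{-1}(\cN)\git G\qquad\text{and}\qquad X_\theta\cong\big(M\times T^*(G/B)\big)\ham_\theta\,G,
\]
so every projective crepant resolution of $Y$ is a generalised hyperpolygon space.
\end{thm}

For a Kleinian singularity, $M$ is the product of $G$ with the subregular Slodowy slice, and parts (i) and (ii) are the theorem of Brieskorn and Slodowy \cite{Bri,Slo}. In general there is no Lie algebra to start from, and $Y$ may have no Hamiltonian symmetry at all. Nevertheless, the exceptional divisors always come from the Springer resolution.

\begin{cor}\label{cor:higgs}
The resolution $X$ carries a principal $B$-bundle and a section $\phi$ of the associated bundle of nilradicals, such that the component of $\phi$ along the $i$-th simple root vanishes precisely on the divisor $E_i$.
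\end{cor}

\subsection{The other exceptional quotient singularity}
The known symplectic quotient singularities with a projective crepant resolution are built from symmetric powers of Kleinian singularities and two exceptional fourfolds. By \cite{BCRSW}, all of these are quiver varieties, except possibly
\[
\C^4/G_4=(\h\oplus\h^*)/G_4,
\]
where $G_4$ is the binary tetrahedral group acting on $\h=\C^2$ as a complex reflection group \cite{Bel,LS}. This singularity is a Hamiltonian reduction \cite[Example~5.6]{BLLT}, but \cite{BCRSW} leaves open whether its resolutions arise by variation of GIT quotient.

Write $\Om(\mathfrak k)$ for the closure of the minimal nilpotent orbit of a simple Lie algebra $\mathfrak k$. The inclusions $\mathfrak{sl}_3\subset\g_2\subset\mathfrak{so}_7$ give Hamiltonian actions of $\SL_3$ on $\Om(\g_2)$ and $\Om(\mathfrak{so}_7)$.

\begin{thm}\label{thm:G4}
For $Y=\C^4/G_4$, we have $G=\SL_3$ and $M=\Om(\g_2)\times\Om(\mathfrak{so}_7)$. In particular, the projective crepant resolutions of $\C^4/G_4$ are the spaces
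\[
\big(\Om(\g_2)\times\Om(\mathfrak{so}_7)\times T^*(\SL_3/B)\big)\ham_\theta\,\SL_3
\]
for general strictly dominant $\theta$, and the total space of the universal Poisson deformation of $\C^4/G_4$ is $\big(\Om(\g_2)\times\Om(\mathfrak{so}_7)\big)\git\SL_3$.
\end{thm}

The proof uses no computer calculation. The last two factors are Hamiltonian reductions of vector spaces, but we use $\Om(\g_2)$ as it stands. We therefore do not decide whether the resolutions of $\C^4/G_4$ are Hamiltonian reductions of a \emph{vector space}.

\subsection{Relation to earlier work}
Namikawa \cite{Na2,Na3,Na4} constructed the group $W$ and the families $\cX_\theta$ and $\cY$, and showed that they behave like the adjoint quotient and its simultaneous resolution. McGerty--Nevins \cite{MN} develop the corresponding Springer theory. Theorem~\ref{thm:main} realises this analogy by an actual group action. Descriptions of all crepant resolutions by Hamiltonian reduction were known in particular cases, including large classes of quiver varieties \cite{BCS} and the nilpotent cone \cite{BG}. Cox rings always give a construction by variation of GIT quotient for a torus, though not a Hamiltonian one; see \cite{DBG} for $G_4$.

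Our construction borrows three ideas. The symplectic torus bundle in Lemma~\ref{lem:twistor} is Kaledin's \cite{Ka1}. We pass from torus bundles to $G$-bundles following Donagi--Gaitsgory \cite{DG}. The use of $T^*(G/U)$ with its Weyl group action is modelled on Ginzburg--Kazhdan \cite{GK}. The shape of the answer is also suggested by the S-duality of Gaiotto--Witten \cite{GW}. What has to be shown is that the resulting ring is finitely generated, and that its GIT quotients are correct over the deep strata of $Y$, where the construction gives no direct information.

Sections~\ref{sec:torus} and \ref{sec:M} construct $M$. Section~\ref{sec:GIT} identifies its GIT quotients and completes goal (a). Goal (b) occupies Section~\ref{sec:G4}.

\section{Poisson deformations and a torus bundle}\label{sec:torus}

In this section we compare the deformation of $X$ with that of $T^*(G/B)$. The outcome is a symplectic variety $Q$ with commuting actions of $G$ and $W$.

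\subsection{Universal deformations}
We use the following results of Kaledin--Verbitsky \cite{KV} and Namikawa \cite{Na2,Na3,Na4}; see also \cite{AW} and \cite[Section~2]{BPW}.
\begin{enumerate}
\item[(F1)] The group $\Lambda$ is a lattice, and $\fP=H^2(X,\C)$. The matrix $(-E_i\cdot\ell_j)$ is a Cartan matrix of finite type, and the reflections $\lambda\mapsto\lambda+(\lambda\cdot\ell_i)E_i$ generate $W$. The movable cone is the dominant cone, and it is the union of the nef cones of the finitely many projective crepant resolutions.
\item[(F2)] There is a unique graded Poisson deformation $\cX\to\fP$ of $X$ whose relative symplectic form $\omega$ has the tautological class in $H^2_{\mathrm{dR}}(\cX/\fP)=\fP\otimes\C[\fP]$. It is topologically trivial, $\Pic(\cX)=\Lambda$, and $H^1(\cX,\cO)=0$.
\item[(F3)] The affinisation of $\cX$ is $\tY:=\cY\times_\fc\fP$. The map $\cX\to\tY$ is projective. On every fibre over $\fP$ it is a crepant resolution of a normal variety, and on a general fibre it is an isomorphism. Likewise $\cX_\theta\to\tY$ is a small resolution, on which $L_\theta$ is relatively ample.
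\end{enumerate}
Since $\tY$ has a small crepant resolution, it is terminal. Let $\cY^\circ$ be the locus where $\cY\to\fc$ is smooth. Then $\cU:=\cY^\circ\times_\fc\fP$ is a big open subset of both $\tY$ and $\cX$.

Let $T$ be the torus with character lattice $\Lambda$, and let $\cT\to\cX$ be the principal $T$-bundle with associated line bundles $L_\lambda$. The corresponding bundle over $\tg$ is $\cT_G=T^*(G/U)$, where $U$ is the unipotent radical of $B$.

\begin{lem}\label{lem:twistor}
The variety $\cT$ has a $T$-invariant symplectic form with moment map $\cT\to\fP$, whose reduced forms are given by $\omega$.
\end{lem}
\begin{proof}
Choose a basis $\lambda_i$ of $\Lambda$, with coordinates $t_i$ on $\fP$. By (F2), the class $[\omega]-\sum t_ic_1(L_{\lambda_i})$ vanishes in relative de Rham cohomology. As $H^1(\cX,\cO)=0$, it already vanishes in $\mathbb H^2(\cX,\Omega^{\geq1}_{\cX/\fP})$. In \v{C}ech terms, there are local relative primitives $b$ of $\omega$ such that the forms $b+\sum t_i\,d\log z_i$ glue on $\cT$, where the $z_i$ are local fibre coordinates. Using $H^1(\cX,\cO)=0$ again, lift this relative form to an absolute $T$-invariant one-form $\beta$. For $\xi\in\operatorname{Lie}T$ we have $\iota_\xi d\beta=-d\langle t,\xi\rangle$, and $d\beta$ restricts to the pullback of $\omega$ on each fibre over $\fP$. These two properties imply that $d\beta$ is nondegenerate.
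\end{proof}

\subsection{The action of the Weyl group}
Over the regular locus we have $\tg_{\mathrm{reg}}=\g^*_{\mathrm{reg}}\times_\fc\fP$. Set
\[
S=\cY^\circ\times_\fc\g^*_{\mathrm{reg}},\qquad \tS=S\times_\fc\fP=\cU\times_\fP\tg_{\mathrm{reg}},\qquad Q=\big((\cT\times_\fP\cT_G)/T\big)\big|_{\tS}.
\]
Thus $Q\to\tS$ is the principal $T$-bundle of isomorphisms between $\cT$ and $\cT_G$. It is open in the Hamiltonian reduction of $\cT\times\cT_G$ by $T$, the second factor having the opposite form, so it is symplectic. Its projections to $\fP$ and $\g^*$ are moment maps for $T$ and $G$, up to signs that we suppress.

For a linear subspace $H\subseteq\fP$, the preimage $\tS_H\subseteq\tS$ is a big open subset of the normal affine cone $(\cY\times_\fc\g^*)\times_\fc H$. Hence
\begin{equation}\label{eq:units}
\text{every invertible function on }\tS_H\text{ is constant.}
\end{equation}
The group $W$ acts on $\tS$ through $\fP$, and it fixes $\tS_0=Y_{\mathrm{reg}}\times\cN_{\mathrm{reg}}$ pointwise. Choose a point $q_0\in Q$ over $\tS_0$.

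\begin{lem}\label{lem:W}
The action of $W$ lifts uniquely to an action on $Q$ that fixes $q_0$ and satisfies $w(tq)=w(t)w(q)$ for $t\in T$. It commutes with $G$. Moreover, $Q$ has a $(G\times W)$-invariant symplectic form with moment map $Q\to\g^*$.
\end{lem}
\begin{proof}
For general $\nu\in\fP$, the element $w$ gives a symplectic isomorphism $\cX_\nu\to\cX_{w\nu}$ of fibres. The induced map on $H^2=\fP$ is independent of $\nu$ and sends $w\nu$ to $\nu$, so it is $w^{-1}$. Therefore $w^*L_\lambda\cong L_{w^{-1}\lambda}$ on $\cU$, and likewise on $\tg_{\mathrm{reg}}$. So $w$ lifts to $Q$ compatibly with its action on $T$. By \eqref{eq:units}, two lifts differ by an element of $T$, so exactly one lift fixes $q_0$. These lifts define an action.

The commutator of $w$ with the action of $G$ is a homomorphism $G\to T$. It is trivial on the derived group. It is also trivial on the centre, which acts on $Q$ through $T^W$. Hence it is trivial.

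Each $W$-translate of the symplectic form on $Q$ has the same moment maps for $T$ and $G$. It also has the same reduced forms on the fibres of $\tS\to\fP$, because these are pulled back from $S$. The average over $W$ shares these properties, so it is nondegenerate as in Lemma~\ref{lem:twistor}.
\end{proof}

For a root $\alpha$, let $H_\alpha\subset\fP$ be the hyperplane fixed by the reflection $s_\alpha$.

\begin{lem}\label{lem:C}
The fixed locus of $s_\alpha$ in $Q$ contains a unique principal $(\ker\alpha)$-subbundle $C_\alpha\to\tS_{H_\alpha}$ through $q_0$. We have $wC_\alpha=C_{w\alpha}$.
\end{lem}
\begin{proof}
Over $\tS_{H_\alpha}$, the reflection $s_\alpha$ acts on $Q/\alpha^\vee(\C^\times)$ through a map to the torus $T/\alpha^\vee(\C^\times)$. This map is constant by \eqref{eq:units}, and it is trivial because $q_0$ is fixed. So for each $q$ over $\tS_{H_\alpha}$ we have $s_\alpha q=\alpha^\vee(c)q$ for some $c$, and then $s_\alpha(tq)=\alpha^\vee(c/\alpha(t))\,tq$. It follows that the fixed locus is a principal $T^{s_\alpha}$-bundle over $\tS_{H_\alpha}$. Its quotient by $\ker\alpha$ is a principal bundle for $\alpha(T^{s_\alpha})\subseteq\{\pm1\}$, and we must show that this \'etale cover is trivial.

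The line bundle $L_\alpha$ is trivial on $Y_{\mathrm{reg}}$, since $\alpha$ is an integral combination of the $E_i$. For the same reason it is trivial on $\cN_{\mathrm{reg}}$. Together with \eqref{eq:units}, this shows that the cover is trivial over $\tS_0$. Suppose that it is a connected double cover of $\tS_{H_\alpha}$. Then it extends to a normal affine cone, finite over $(\cY\times_\fc\g^*)\times_\fc H_\alpha$. The fibre of this cone over $0\in H_\alpha$ is cut out by $\dim H_\alpha$ equations, so it is connected in codimension one by Grothendieck's connectedness theorem. But the part of the fibre over $\tS_0$ is big and disconnected, a contradiction. The last claim follows from uniqueness.
\end{proof}

\section{The symplectic variety $M$}\label{sec:M}

We now modify $Q/W$ along the discriminant to obtain a principal $G$-bundle over $\cY^\circ$. The variety $M$ is its affine closure.

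\subsection{A principal bundle}
For $c\in\fc$, let $\fP_c$ be the scheme-theoretic fibre of $\fP\to\fc$. Let $J\to\fc$ be the group scheme of regular centralisers, so $J_c=G_x$ for any $x\in\g^*_{\mathrm{reg}}$ over $c$. By \cite{DG} and \cite[Proposition~2.4.7]{Ngo}, the action of $G_x$ on the fibres of $\cT_G$ identifies $J$ with the group scheme of $W$-equivariant maps $\varphi\colon\fP_c\to T$ such that $\alpha(\varphi(\nu))=1$ for all points $\nu\in\fP_c\cap H_\alpha$.

Define $P\to S$ in the same way. Its fibre at a point $s\in S$ over $c$ consists of the $W$-equivariant sections of $Q$ over $\{s\}\times\fP_c$ that send the points of each $H_\alpha$ into $C_\alpha$. Thus $P$ is open in the $W$-fixed locus of the Weil restriction of $Q$ along the finite flat map $\tS\to S$. In particular, $P$ is smooth over $S$. Evaluation of sections gives a $(G\times W)$-equivariant morphism
\begin{equation}\label{eq:ev}
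P\times_\fc\fP=P\times_{\g^*}\tg\longrightarrow Q.
\end{equation}

\begin{prop}\label{prop:P}
The projection $P\to\cY^\circ$ is a principal $G$-bundle, and $P$ has a $G$-invariant symplectic form with moment map $P\to\g^*_{\mathrm{reg}}$. The projection $P\to\cY^\circ$ is Poisson. The pullbacks of $L_\lambda$ from $\tg$ and from $\cU$ to $P\times_{\g^*}\tg$ are $G$-equivariantly isomorphic.
\end{prop}
\begin{proof}
We first show that $P\to S$ is surjective. Given $(s,\nu)\in\tS$, choose a simple system among the roots $\alpha$ with $\nu\in H_\alpha$. These roots are linearly independent, so the corresponding $C_\alpha$ have a common point in the fibre of $Q$ at $(s,\nu)$. This point is fixed by the stabiliser $W_\nu$, so it lies in every $C_\alpha$ with $\nu\in H_\alpha$. By smoothness and averaging, it extends to a $W_\nu$-equivariant section over the component of $\fP_c$ at $\nu$. Translating by $W$ gives a point of $P$.

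It follows that $P\to S$ is a $J$-torsor. The stabiliser $G_x$ of a point $(y,x)\in S$ acts simply transitively on the fibre, by the description of $J$. Since the fibres of $\g^*_{\mathrm{reg}}\to\fc$ are $G$-orbits, $P\to\cY^\circ$ is a principal $G$-bundle.

The map \eqref{eq:ev} induces $P\to Q/W$, which is an isomorphism away from the discriminant. Near a general point of the discriminant, only one reflection $s_\alpha$ has fixed points. There $P$ is, \'etale locally, an open subset of the Hilbert scheme of $s_\alpha$-orbits in $Q$. The fixed locus of $s_\alpha$ is smooth of codimension two, so this Hilbert scheme is the crepant resolution of a transversal $A_1$ singularity. Hence the form of Lemma~\ref{lem:W} is regular and nondegenerate on a big open subset of $P$, and so on all of $P$.

The claims about the moment map and the Poisson bracket can be checked away from the discriminant, where they hold on $Q$. The last claim follows from \eqref{eq:ev}, since $\cT$ and $\cT_G$ are tautologically isomorphic over $Q$.
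\end{proof}

\subsection{Finite generation}
Both $Q$ and $P$ are quasi-affine, being affine over quasi-affine varieties. To control their rings of functions we apply the following lemma twice.

\begin{lem}\label{lem:fg}
Let $V$ be a $\Q$-factorial variety, projective over an affine variety, and let $(V,\Delta)$ be a klt pair with $-(K_V+\Delta)$ ample. Let $D$ be an effective divisor whose class is big over the base. Then $\C[V\smallsetminus D]$ is finitely generated, and its spectrum has rational singularities.
\end{lem}
\begin{proof}
By \cite[Corollary~1.3.2]{BCHM}, the ring $R=\bigoplus_{k\ge0}H^0(V,kD)$ is finitely generated. The variety $\Proj R$ is a birational contraction of $V$, so it also carries a klt pair and has rational singularities. The open subset of $\Proj R$ where the section defining $D$ is nonzero is $\Spec\C[V\smallsetminus D]$.
\end{proof}

\begin{prop}\label{prop:M}
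The ring $\C[P]$ is finitely generated, and $M:=\Spec\C[P]$ is a symplectic variety containing $P$ as a big open subset. We have $M\git G=\cY$, and $P$ is the preimage of $\cY^\circ$.
\end{prop}
\begin{proof}
We treat $Q$ first. The variety $V_0=\cX\times_\fP\tg$ is smooth with trivial canonical bundle. It is projective and birational over an affine variety, so it carries an effective divisor $F$ with $-F$ ample. The subset $\tS\subset V_0$ is big, and $Q$ extends to a $T$-bundle over $V_0$. Compactify this to a bundle $V\to V_0$ whose fibre is a product of projective lines, and let $D\sim-K_V$ be the boundary. For $m\gg0$ the divisor $D-mF$ is ample. So Lemma~\ref{lem:fg} applies with $\Delta=(1-\epsilon)D+\epsilon mF$ for small $\epsilon>0$.

Thus $\Spec\C[Q]$ is a variety with rational singularities, and it contains the symplectic manifold $Q$ as a big open subset. It is therefore a symplectic variety, by \cite[Theorem~6]{Na1}. So is $Z:=\Spec\C[Q]^W$, by \cite[Proposition~2.4]{Bea}.

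Let $\widehat Z\to Z$ be a $\Q$-factorial terminalisation. The birational morphism $P\to Z$ preserves the symplectic forms. Hence every prime divisor of $P$ has discrepancy zero over $Z$, and so appears on $\widehat Z$. Let $D'$ be the sum of the finitely many prime divisors of $\widehat Z$ that do not appear on $P$. Then $\C[P]=\C[\widehat Z\smallsetminus D']$. As $\widehat Z\to Z$ is crepant and birational, Lemma~\ref{lem:fg} applies, with $\Delta$ a small multiple of an effective anti-ample divisor. As before, we conclude that $M$ is a symplectic variety in which $P$ is big.

Finally, $\C[M]^G=\C[\cY^\circ]=\C[\cY]$. The subset $P$ is the whole preimage of $\cY^\circ$ because it is big and affine over $\cY^\circ$.
\end{proof}

This proves parts (i) and (iii) of Theorem~\ref{thm:main}.

\section{All crepant resolutions arise by variation of GIT quotient}\label{sec:GIT}

\subsection{The semistable locus}
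We have no description of $M\smallsetminus P$. The next lemma, valid for any affine symplectic variety with a Hamiltonian $G$-action, makes one unnecessary.

\begin{lem}\label{lem:ss}
For general strictly dominant $\theta$, the group $G$ acts with finite stabilisers on the semistable locus of $M\times_{\g^*}\tg$. This locus is normal and flat over $\fP$, and the preimage of $M_{\mathrm{reg}}$ in it is big. If the quotient is smooth and connected, and the action is generically free, then the action is free.
\end{lem}
\begin{proof}
The stabiliser of a point on a closed semistable orbit is reductive and lies in a Borel subgroup. After conjugation, its identity component is a subtorus of $T$ on which $\theta$ is trivial, and it is the identity component of the $T$-stabiliser of a point of $M$. Only finitely many subtori arise from $M$ in this way. So for general $\theta$, all semistable points have finite stabilisers.

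Now let a group act on a Poisson variety with moment map $(m_i)$, and let $x$ have finite stabiliser. There are functions $f_j$ with $\{m_i,f_j\}(x)=\delta_{ij}$. The Hamiltonian flows of the $f_j$ show that, analytically near $x$, the moment map is the projection from a product. Applying this to the action of $G\times T$ on $M\times T^*(G/U)$ gives the second claim.

For the last claim, the quotient is \'etale locally the quotient of a normal slice by a finite stabiliser $\Gamma$, which acts faithfully. Over $M_{\mathrm{reg}}$, the slice is a smooth family of symplectic manifolds over $\fP$, so $\Gamma$ preserves a volume form. Hence $\Gamma$ acts freely in codimension one. As the quotient is smooth, purity of the branch locus gives $\Gamma=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Put $\cX'=(M\times_{\g^*}\tg)\git_\theta\,G$. It is projective over $\tY$, and by Lemma~\ref{lem:ss} it is normal and flat over $\fP$. Being a Hamiltonian reduction, it has a Poisson structure over $\fP$ for which $\cX'\to\tY$ is Poisson.

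For general $\nu\in\fP$, the fibre of $M\times_{\g^*}\tg$ is the affine variety $\mu^{-1}(G\nu)$. The variety $M$ has finitely many symplectic leaves \cite{Ka2}, and $\nu$ is a regular value of $\mu$ on each of them. So all stabilisers in $\mu^{-1}(G\nu)$ are finite, all orbits are closed, and all points are semistable. Thus $\cX'\to\tY$ is an isomorphism over $\nu$. By flatness, $\cX'$ is irreducible and birational to $\tY$.

The top power of the Poisson bivector trivialises $-K_{\tY}$, and it is a regular section of $-K_{\cX'}$. An exceptional divisor of $\cX'\to\tY$ would therefore have discrepancy at most zero. Since $\tY$ is terminal, there is none.

Over $\cU$, the space $M\times_{\g^*}\tg$ is the principal bundle $P\times_{\g^*}\tg$. By Proposition~\ref{prop:P}, each $L_\lambda$ descends to $L_\lambda$ there. So $\cX'$ and $\cX_\theta$ are normal small modifications of $\tY$ on which the same class is relatively ample. Both are therefore equal to $\Proj\bigoplus_{k\geq0}H^0(\cU,L_{k\theta})$. The action is free by Lemma~\ref{lem:ss}. The formulae for $Y$ and $X_\theta$ follow on taking fibres over zero.
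\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:higgs}]
Choose $\theta$ ample on $X$. Theorem~\ref{thm:main}(ii) gives a morphism from $X$ to the quotient stack $[T^*(G/B)/G]$, which is the required pair of a $B$-bundle and a section $\phi$. The $i$-th simple component of $\phi$ is a section of $L_{-\alpha_i}=\cO(E_i)$. It has no zeros over $Y_{\mathrm{reg}}$, because $\mu(P)\subseteq\g^*_{\mathrm{reg}}$. Its divisor is thus a combination of the $E_j$, and these are independent in $\Pic(X)$.
\end{proof}

\subsection{Uniqueness}
Suppose that $M'$ satisfies (i)--(iii), and let $P'\subseteq M'$ be the principal bundle in (iii). We may shrink $P'$ to lie over $\cY^\circ$. Since $G$ acts freely, the moment map is smooth on $P'$, so we may also assume that it takes regular values. Then $P'$ is a $J$-torsor over a big open subset of $S$. It is big in $M'$ and affine over its image in $\cY$, so it is a union of fibres of $M'\to\cY$. In particular, $P'\times_\fc\fP$ is semistable.

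The identification of line bundles in (ii) gives a $G$-equivariant map $P'\times_\fc\fP\to Q$. This exhibits $Q$, over a big open subset of $\tS$, as the $T$-bundle induced from $P'$ along $J\times_\fc\fP\to T$. That homomorphism is $W$-equivariant, so we obtain a lift of the action of $W$. It extends to all of $Q$ by normality.

The points of $P'$ give equivariant sections of $Q$. Over a general point of $H_\alpha$, their values form a principal $(\ker\alpha)$-bundle of $s_\alpha$-fixed points. By the first paragraph of the proof of Lemma~\ref{lem:C}, this is a rational section of an \'etale cover, so it extends to a bundle $C'_\alpha$ over $\tS_{H_\alpha}$. The $C'_\alpha$ for simple $\alpha$ have a common point in the fibre containing $q_0$. After translating by $T$, we may assume that this point is $q_0$. The action of $W$ then fixes $q_0$, so it is the action of Lemma~\ref{lem:W}, and $C'_\alpha=C_\alpha$ for all $\alpha$. We obtain a morphism of $J$-torsors $P'\to P$ over a big open subset of $S$. Hence $\C[M']=\C[M]$, and Theorem~\ref{thm:main} is proved.\qed

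\section{The binary tetrahedral group}\label{sec:G4}

In this section $Y=(\h\oplus\h^*)/G_4$, and $X$ is a projective crepant resolution. The singular locus of $Y$ is an irreducible surface, with transversal type $A_2$ away from the origin. Let
\[
Y^\circ=\big((\h\smallsetminus0)\times\h^*\big)/G_4,
\]
and let $X^\circ\subset X$ be its preimage. Every exceptional divisor dominates the singular surface, so $X^\circ$ is big. We write $M'=\Om(\g_2)\times\Om(\mathfrak{so}_7)$ and $\g=\mathfrak{sl}_3\cong\g^*$, and we let $\widetilde\cN\to\cN$ be the Springer resolution.

\subsection{The moment map equations}
By \cite{BK}, the moment map $\Om(\g_2)\to\g$ is the quotient map onto $\cN$ by the centre $\Z_3$ of $\SL_3$. It is \'etale over the regular orbit and totally ramified elsewhere. By \cite{KP}, $\Om(\mathfrak{so}_7)$ is the Hamiltonian reduction of $\C^2\otimes\C^7$ by $\SL_2$, and $\SL_2$ acts freely away from the fibre over the vertex. Using $\C^7=\C^3\oplus(\C^3)^*\oplus\C$, write a point of $\C^2\otimes\C^7$ as
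\[
q\colon\C^2\to\C^3,\qquad p\colon\C^3\to\C^2,\qquad u=(w,z)\in\C^2 .
\]
Let $K=\SL_3\times\SL_2$. The zero fibre $\Sigma$ of the moment map for $K$ on $\Om(\g_2)\times(\C^2\otimes\C^7)\times\widetilde\cN$ is given, after rescaling the variables, by
\begin{equation}\label{eq:mm}
A+A'+(qp)_0=0,\qquad (pq)_0=\begin{pmatrix}wz&-w^2\\ z^2&-wz\end{pmatrix}.
\end{equation}
Here $A,A'\in\cN$ are the images of the first and last factors, and the subscript denotes the traceless part. Thus $\Sigma\git\SL_2=M'\times_{\g}\widetilde\cN$, where we absorb a sign into $A'$.

\begin{prop}\label{prop:open}
Let $\Sigma_1\subset\Sigma$ be the open subset where $q$ is injective and $A$ does not preserve the image of $q$. Then $\Sigma_1$ has a big open subset $\Sigma^\circ$ that is a principal $K$-bundle over $X^\circ$, compatibly with the symplectic forms. The bundle $L_\lambda$ descends to a line bundle with degrees $\langle\lambda,\alpha_1^\vee\rangle$ and $\langle\lambda,\alpha_2^\vee\rangle$ on the two exceptional curves.
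\end{prop}
\begin{proof}
Use $K$ to make $q$ the standard inclusion and to make the bottom row of $A$ equal to $(0,1,*)$. The subgroup preserving these conditions is the unitriangular group $U\subset\SL_3$, which maps to $\SL_2$ by its upper left block. Let $V\cong\C^2$ be the kernel of this map, so that $U/V=\Ga$. The first equation in \eqref{eq:mm} says that the bottom row of $A'$ is $(0,-1,*)$, and it then determines $p$.

Conjugation by $\tau\in V$ adds $\tau$ to the second column of the upper left $2\times2$ block of $A$. So $A$ is uniquely $V$-conjugate to a matrix
\[
\begin{pmatrix}t&0&\gamma\\ \beta&0&\varepsilon\\ 0&1&-t\end{pmatrix},
\]
whose characteristic polynomial is $x^3-(t^2+\varepsilon)x+t\varepsilon-\beta\gamma$. The nilpotent matrices of this form make up the $A_2$ surface $R=\{\beta\gamma+t^3=0\}$. The same discussion applies to $-A'$.

The preimages of $R$ in $\Om(\g_2)$ and in $\widetilde\cN$ are reductions of symplectic manifolds by free actions of $V$, so they are smooth symplectic surfaces. The first is a triple cover of $R$, totally ramified over the singular point and \'etale elsewhere. It is therefore $\C^2$, with Darboux coordinates $a,b$ such that $\beta=a^3$. The second is the minimal resolution $\widetilde R$, whose exceptional curves form the subregular Springer fibre.

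The second equation in \eqref{eq:mm} prescribes the traceless part of the upper left block of $A+A'$. Let $\tau,\tau'\in V$ be the elements that conjugate the normal forms to $A$ and $A'$. The diagonal and upper right entries of the equation determine $\tau-\tau'$ uniquely. The lower left entry reads
\begin{equation}\label{eq:ham}
a^3+\beta'+z^2=0,\qquad\text{where }\beta'=A'_{21}.
\end{equation}
So $[\Sigma_1/K]$ is the quotient by $\Ga$ of the hypersurface \eqref{eq:ham} in $\C^2_{a,b}\times\widetilde R\times\C^2_{z,w}$. As $q$ is constant, the symplectic form restricts to the product form. The group $\Ga$ acts by the Hamiltonian flow of the left side of \eqref{eq:ham}. It translates $b$ and $w$ by nonzero multiples of $a^2$ and $z$. Let $\Sigma^\circ$ be the locus $(a,z)\neq0$. There the action is locally trivial. The complement has dimension three in the five-dimensional hypersurface, so $\Sigma^\circ$ is big in $\Sigma_1$.

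To identify the quotient, first replace $\widetilde R$ by $R=\C^2_{a',b'}/\Z_3$, with $\beta'=a'^3$. The reduction of $T^*(\C^3\smallsetminus 0)$ by the flow of $a^3+a'^3+z^2$ is the cotangent bundle of the smooth locus of the surface
\[
a^3+a'^3+z^2=0 .
\]
This is Klein's equation for $\h/Q_8$, where $Q_8=[G_4,G_4]$. Here $a$ and $z$ are the basic invariants of $G_4$, of degrees $4$ and $6$, and $a'$ is the quartic vanishing on the reflecting lines. The group $G_4/Q_8=\Z_3$ acts by scaling $a'$. So with $R$ in place of $\widetilde R$, the quotient is $T^*(\h\smallsetminus0)/G_4=Y^\circ$. With $\widetilde R$, it is the unique crepant resolution $X^\circ$ of $Y^\circ$. The degrees of $L_\lambda$ are its degrees on the subregular Springer fibre.
\end{proof}

\begin{lem}\label{lem:dim}
The complement $\Sigma\smallsetminus\Sigma_1$ has dimension at most $13$.
\end{lem}
\begin{proof}
The point of $\Om(\g_2)$ and the vector $u$ are determined up to finitely many choices by $A$ and $pq$. So we may forget them, and require only that $(pq)_0$ be nilpotent.

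Fix a plane $\Pi\subset\C^3$. The nilpotent matrices preserving $\Pi$ form an irreducible variety of dimension $4$. Those of rank one form a subset of dimension $3$, and those vanishing on $\Pi$ form a subset of dimension $2$. Springer fibres have dimension $0$, $1$ and $3$ in ranks $2$, $1$ and $0$. Hence in $\widetilde\cN$ the locus $A'\Pi\subseteq\Pi$ has dimension $4$, and the locus $A'\Pi=0$ has dimension $3$. Dually, the locus where $A'$ preserves a given line has dimension $4$.

Suppose that $q$ is injective and that $A$ preserves its image $\Pi$. Then $A'$ also preserves $\Pi$, and $p$ is determined. Nilpotence of $(pq)_0$ gives $\tr(A|_\Pi A'|_\Pi)=0$, a nontrivial condition on $A$ unless $A'\Pi=0$. This locus has dimension at most $6+7=13$.

Suppose instead that $q$ is not injective. Then $pq$ is singular with equal eigenvalues, so $qp$ is nilpotent of rank at most one. The pairs $(q,p)$ with $qp=0$ form a variety of dimension $7$, and they contribute at most $7+6=13$. The other pairs form a variety of dimension $4+5=9$. For such a pair, conjugate $qp$ to the elementary matrix $e_{13}$. Nilpotence of $A'+e_{13}$ gives $A'_{31}=0$ and $A'_{32}A'_{21}=0$. So $A'$ preserves a given plane or a given line, and the contribution is at most $9+4=13$.
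\end{proof}

\subsection{The isomorphism}
\begin{proof}[Proof of Theorem~\ref{thm:G4}]
Since $Y$ is $\Q$-factorial, a line bundle on $X$ is determined by its degrees on the two exceptional curves. All pairs of degrees occur by Proposition~\ref{prop:open}. So $\Pic(X)$ is the weight lattice of type $A_2$, and $G=\SL_3$.

The scheme $\Sigma$ is cut out by $11$ equations in a Cohen--Macaulay variety of dimension $26$. By Proposition~\ref{prop:open} and Lemma~\ref{lem:dim}, it has dimension $15$ and $\Sigma^\circ$ is big in it. Hence $\Sigma$ is Cohen--Macaulay, and for every weight $\lambda$ we have
\[
H^0(M'\times_\g\widetilde\cN,L_\lambda)^{G}=H^0(\Sigma,L_\lambda)^K=H^0(X^\circ,L_\lambda)=H^0(X,L_\lambda).
\]
Summing over the multiples of a general strictly dominant $\theta$ gives
\[
(M'\times\widetilde\cN)\ham_\theta\,G\cong X_\theta .
\]
It also shows that $\Sigma^\circ$ is semistable.

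It remains to verify (i)--(iii) of Theorem~\ref{thm:main} for $M'$. By Lemma~\ref{lem:ss}, the quotient $(M'\times_\g\tg)\git_\theta\,G$ is a graded Poisson deformation of $X_\theta$ over $\fP$, and $G$ acts freely on the semistable locus. By the Duistermaat--Heckman theorem, the class of its relative symplectic form is tautological. So it is $\cX_\theta$, by (F2).

The unstable locus in $M'\times_\g\widetilde\cN$ has dimension at most $13-3=10$; note that the locus over the vertex of $\Om(\mathfrak{so}_7)$ has dimension only $6$. Using the contracting $\C^\times$-action, we see that the unstable locus in $M'\times_\g\tg$ has dimension at most $12=\dim M'-2$. So the principal bundle over $\cU$ is big in $M'\times_\g\tg$.

The proper surjection $M'\times_\g\tg\to M'$ is therefore finite over a big open subset, on which $\mu$ takes regular values. Removing the image of the complement of the bundle, we obtain a $G$-stable big open subset $P'\subset M'$ such that $P'\times_\fc\fP$ is a principal $G$-bundle over a big open subset of $\cU$. It follows that $(M'\git G)\times_\fc\fP=\tY$. Thus $M'\git G$ is a graded Poisson deformation of $Y$ whose classifying map $\fc\to\fc$ is the identity. This gives (i) and (ii), and (iii) follows by descent along $\fP\to\fc$. By uniqueness, $M=M'$.
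\end{proof}

\end{document}
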